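\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem{question}[prop]{Question}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{remark}[prop]{Remark}

\def\ZZ{\mathbb Z}
\def\At{\mathcal A}
\def\Loc{\mathcal L}
\def\XX{\mathcal X}
\def\sd{\mathbin{\triangle}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\con}{con}

\keywords{compact open subgroup, subnormal subgroup, CAT(0) cube complex, property (T), scale function}

\begin{document}

\title[Compact open subgroups and geometry]{Compact open subgroups and geometry: cube complexes and property (T)}
\author{Claude}
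\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The prosoluble residuals of the compact, open subgroups of a totally disconnected, locally compact group $G$ are shown to be the vertices of a CAT(0) cube complex on which $G$ acts. There is a fixed vertex precisely when $G$ is locally prosoluble modulo a compact, normal subgroup. It follows that every totally disconnected, locally compact group with Kazhdan's property~(T) has that form.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A totally disconnected, locally compact group, $G$, has a base of identity neighborhoods consisting of compact, open subgroups~\cite{vD}, and any two such subgroups are commensurate. Much of the structure theory of $G$ comes from measuring how they are moved by conjugation. The best known measure is the \emph{scale},
\begin{equation*}
s(x) = \min\left\{ [xVx^{-1} : xVx^{-1}\cap V] \colon V\leqslant G \text{ compact and open}\right\},
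\end{equation*}
see~\cite{Willis94,Willis01}. In~\cite{BRW}, Baumgartner, Ramagge and Willis set the goal of constructing, from $G$ alone, a geometric object on which $G$ acts, and anticipate that the action will be faithful when $G$ is simple and not discrete. Their model is the recovery by Tits~\cite{Tits} of a tree from the maximal compact subgroups of its automorphism group. They propose to use the semigroups on which $s$ is multiplicative, and carry the proposal out for groups acting $2$-transitively on the ends of a tree.

An index is only a number and does not record which part of $V$ is lost on passing to $xVx^{-1}$. This paper proceeds from the observation that the non-abelian composition factors which are lost can be named individually, by certain subgroups of $G$ called \emph{atoms}. It will be seen in Theorem~\ref{thm:complex} that the atoms are the hyperplanes of a CAT(0) cube complex, $\XX(G)$, whose vertices are the prosoluble residuals of the compact, open subgroups. No hypothesis on $G$ is needed and no choices are made. When $G$ is the automorphism group of a homogeneous tree of valency at least~$6$, the tree may be read off from one orbit in $\XX(G)$. Section~\ref{sec:scale} relates the action to the scale and to the semigroups of~\cite{BRW}.

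The main result, Theorem~\ref{thm:main}, decides when $G$ fixes a vertex of $\XX(G)$ and has the following consequence: \emph{if $G$ has Kazhdan's property~(T), then there is a compact, normal subgroup $K$ such that $G/K$ has an open prosoluble subgroup.} A topologically simple group is therefore either locally prosoluble or acts faithfully and with unbounded orbits on a CAT(0) cube complex. Caprace and Monod ask in~\cite{CM} for new non-discrete, compactly generated simple groups with property~(T), and whether such a group can have a non-trivial centralizer lattice. The theorem confines both questions to locally prosoluble groups. It also restricts the commensurated subgroups of every discrete Kazhdan group, and produces a tree for those compactly generated groups whose proper open subgroups are compact and which fix no vertex.

The finite group theory that is used is due to Wielandt~\cite{Wi39,Wi81}. Arguments about vertex stabilizers in the tradition of Thompson and Wielandt were applied to non-discrete groups by Burger and Mozes~\cite[Proposition~2.1.2]{BM}. Local prosolubility is studied for compactly generated simple groups in~\cite[Theorem~H]{CRW} and for groups acting on trees in~\cite{Reid}. Le~Boudec~\cite{LB} counts composition factors in order to define homomorphisms on commensurators, and here the count is replaced by a set. The passage from a commensurated set to a cube complex, and the conflict with property~(T), go back to Sageev~\cite{Sageev} and Niblo and Roller~\cite{NR}, see also~\cite{Cornulier}. The description of a median graph by an order and a compatibility relation is found in~\cite{BC}. Cube complexes have been built for particular groups, such as those of Neretin~\cite{GLU}, from the trees used to define them. What is new is that a commensurated set is present in the local structure of every $G$.

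The construction falls short of the goal of~\cite{BRW} in one plain respect. A locally prosoluble group always fixes a vertex of $\XX(G)$, and so the buildings of algebraic groups, for instance, are not recovered. This limitation is discussed in the last section.

Throughout, $G$ is a totally disconnected, locally compact group. It is \emph{locally prosoluble} if it has an open prosoluble subgroup. The \emph{prosoluble residual}, $P^\infty$, of a profinite group $P$ is the smallest closed, normal subgroup with prosoluble quotient. If $A$ is a set of subgroups of $G$, then $xA$ denotes $\{xSx^{-1}\colon S\in A\}$, and $\sd$ denotes symmetric difference.

\section{Atoms}
\label{sec:atoms}

This section recalls the subgroups that Wielandt matched with the non-abelian composition factors of a finite group, and carries them over to profinite groups. It will follow that any two compact, open subgroups of $G$ have the same atoms, with finitely many exceptions.

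\begin{definition}
\label{defn:atom}
An \emph{atom} of a finite group is a subnormal subgroup that is perfect and has exactly one maximal normal subgroup. An \emph{atom} of a profinite group $P$ is a non-trivial closed subgroup $S$ such that, for every open, normal subgroup $N$, the group $SN/N$ is either trivial or an atom of $P/N$. The set of atoms of $P$ is denoted by $\At(P)$.
\end{definition}

A surjective homomorphism of finite groups sends each atom to an atom or to the trivial group. Hence the two definitions agree when $P$ is finite, and it suffices to test subgroups $N$ belonging to a base of identity neighborhoods.

The first lemma goes back to~\cite{Wi39}. A proof is included because everything else depends on it.

\begin{lemma}
\label{lem:finite}
Let $P$ be a finite group and let $M$ and $N$ be normal subgroups.
\begin{enumerate}
\item If $P=MN$, then every atom of $P$ is contained in $M$ or in $N$.
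\item The map $S\mapsto SN/N$ is a bijection from the set of atoms of $P$ not contained in $N$ to $\At(P/N)$.
\item If neither of two atoms of $P$ contains the other, then each normalizes the other.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Assume that the atom $S$ lies in neither subgroup. After factoring out $M\cap N$, it may be supposed that $P=M\times N$. The projections $S_M$ and $S_N$ of $S$ are then non-trivial and perfect. Since $S$ is subnormal, a sufficiently long commutator $[M,S,\dots,S]$ is contained in $S$. This commutator equals $[M,S_M,\dots,S_M]$, which contains $S_M$. Hence $S_M\leqslant S$, and likewise $S_N\leqslant S$. Then $S=S_M\times S_N$ has more than one maximal normal subgroup, a contradiction.

(2) Let $S$ and $T$ be atoms not contained in $N$ and with $SN=TN$, and choose a chain $T=T_0\trianglelefteq T_1\trianglelefteq\dots\trianglelefteq T_k=P$. If $S\leqslant T_{i+1}$, then
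$$
S\leqslant TN\cap T_{i+1}=T(N\cap T_{i+1})\leqslant T_i(N\cap T_{i+1}).
$$
The last group is a product of two normal subgroups and has $S$ as an atom, whence $S\leqslant T_i$ by~(1). It follows by induction that $S\leqslant T$, and by symmetry that $S=T$.

For surjectivity, let $H/N$ be an atom of $P/N$ and let $S$ be minimal among the subnormal subgroups of $P$ with $SN=H$. Then $S$ is perfect because $[S,S]N=H$. By minimality, every proper normal subgroup of $S$ maps into the unique maximal normal subgroup of $H/N$. The preimage of the latter in $S$ is therefore the only maximal normal subgroup of $S$.

(3) Denote the atoms by $S$ and $T$. It may be supposed that they generate $P$. Let $L$ be the normal closure of $S$. If $T\leqslant L$, then $L=P$, which forces the subnormal subgroup $S$ to be $P$ and to contain $T$. Hence $T\not\leqslant L$. Since every conjugate of $T$ maps onto $P/L$, part~(2) shows that $T$ is normal in $P$. The same argument applies to $S$.
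\end{proof}

The atoms of $P$ that lie in $N$ are the atoms of $N$, and so $|\At(P)|=|\At(N)|+|\At(P/N)|$. The number of atoms is thus the number of non-abelian composition factors. In particular, a finite group has no atoms if and only if it is soluble.

These facts pass to inverse limits as follows.

\begin{lemma}
\label{lem:profinite}
Let $P$ be a profinite group.
\begin{enumerate}
\item An atom of $P$ that lies in a closed subgroup $H$ is an atom of $H$. If $H$ is normal in $P$ or is an atom of $P$, then $\At(H)=\{S\in\At(P)\colon S\leqslant H\}$.
\item If $N$ is open and normal, then $S\mapsto SN/N$ is a bijection $\At(P)\setminus\At(N)\to\At(P/N)$. Every atom has an open normalizer.
\item If $P=MN$ with $M$ and $N$ closed and normal, then $\At(P)=\At(M)\cup\At(N)$.
\item If neither of two atoms of $P$ contains the other, then each normalizes the other.
\item The closed subgroup generated by $\At(P)$ is $P^\infty$, and $\At(P^\infty)=\At(P)$.
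\end{enumerate}
\end{lemma}
\begin{proof}
(1) The groups $H\cap N$, for $N$ open and normal in $P$, form a base of identity neighborhoods in $H$, and $H/(H\cap N)\cong HN/N$. A subnormal subgroup of $P/N$ that lies in $HN/N$ is subnormal there. The converse holds when $HN/N$ is itself subnormal.

(2) By Lemma~\ref{lem:finite}(2), a given atom of $P/N$ lifts to exactly one atom of $P/N'$ for each open, normal $N'\leqslant N$. Uniqueness makes these lifts compatible, and their inverse limit is the one atom of $P$ with the given image. Uniqueness also shows that $N$ normalizes every atom that it does not contain. Each atom is omitted by some $N$.

(3) and (4) If one closed subgroup is not contained in another, then the same is true of their images in $P/L$ for all sufficiently small open, normal subgroups $L$. Both claims therefore follow from Lemma~\ref{lem:finite}.

(5) The closed subgroup $R$ generated by the atoms is normal. By~(2), an open, normal subgroup $N$ contains $R$ if and only if $P/N$ has no atoms, that is, is soluble. Hence $R=P^\infty$, and the second claim follows from~(1).
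\end{proof}

The next result is the source of the geometry.

\begin{prop}
\label{prop:commensurated}
If $U$ and $V$ are compact, open subgroups of $G$, then $\At(U)\sd\At(V)$ is finite.
\end{prop}
\begin{proof}
By comparing both with $U\cap V$, it may be supposed that $V\leqslant U$. The normal core, $N$, of $V$ in $U$ is open and normal in both groups. By Lemma~\ref{lem:profinite}(2), $\At(N)$ is a cofinite subset of each of $\At(U)$ and $\At(V)$.
\end{proof}

\section{The cube complex of a totally disconnected group}
\label{sec:complex}

In this section the sets $\At(U)$ are characterized by conditions that involve only two atoms at a time. The characterization shows that these sets are the vertices of a CAT(0) cube complex, which is then compared with the tree in the case that motivated~\cite{BRW}.

A subgroup of $G$ will be called a \emph{local atom} if it is an atom of some compact, open subgroup, and $\Loc$ will denote the set of local atoms. For $S\in\Loc$, write $T\preceq S$ if $T\in\At(S)$. By Lemma~\ref{lem:profinite}(1), $T$ is then a local atom too and $\preceq$ is a partial order on $\Loc$. Two local atoms are \emph{compatible} if they are comparable in this order or if each normalizes the other.

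\begin{definition}
\label{defn:admissible}
A set $A\subseteq\Loc$ is \emph{admissible} if:
\begin{enumerate}
\item $A$ is a lower set, that is, $T\preceq S$ and $S\in A$ imply $T\in A$;
\item any two members of $A$ are compatible; and
\item $A\sd\At(U)$ is finite for one, and hence every, compact, open subgroup $U$.
\end{enumerate}
\end{definition}

The definition does not say that the members of $A$ lie in a common compact subgroup. That they do is the main point of the next proof.

\begin{prop}
\label{prop:admissible}
The admissible sets are precisely the sets $\At(U)$ with $U$ a compact, open subgroup of $G$.
\end{prop}
\begin{proof}
Each $\At(U)$ is admissible by Lemma~\ref{lem:profinite}(1) and~(4).

For the converse, let $A$ be admissible and fix a compact, open subgroup $U_0$. Choose an open, normal subgroup $N$ of $U_0$ that contains none of the finitely many members of $\At(U_0)\setminus A$. Then $\At(N)$ is a cofinite subset of $A$. List the remaining members of $A$ as $S_1,\dots,S_m$ in such a way that $S_i\preceq S_j$ implies $i\leq j$, and put
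$$
A_j=\At(N)\cup\{S_1,\dots,S_j\}\qquad(0\leq j\leq m).
$$
Each $A_j$ is a lower set. Let $E_j$ be the closed subgroup generated by $A_j$. It will be shown by induction that $E_j$ is compact and $\At(E_j)=A_j$. The case $j=0$ is Lemma~\ref{lem:profinite}(5).

Let $j\geq1$ and consider $T\in A_{j-1}$. Since $A_{j-1}$ is a lower set that omits $S_j$, compatibility leaves two cases: either $T\prec S_j$, or $T$ and $S_j$ normalize each other. In both cases $T$ normalizes $S_j$. In the first case every $S_j$-conjugate of $T$ is an atom of $S_j$ other than $S_j$, and so belongs to $A_{j-1}$. In the second, $T$ is its own only $S_j$-conjugate. Hence $E_{j-1}$ and $S_j$ normalize each other. Their product is therefore the compact group $E_j$, and Lemma~\ref{lem:profinite}(3) gives
$$
\At(E_j)=A_{j-1}\cup\At(S_j)=A_j.
$$

Finally, let $V$ be the group of elements of $N$ that normalize each of $S_1,\dots,S_m$. It is open, by Lemma~\ref{lem:profinite}(2), and normalizes $E_m$. Thus $W=E_mV$ is compact and open and has $E_m$ as a normal subgroup. The set $\At(W)\setminus A$ is finite and none of its members lies in $E_m$. Hence there is an open, normal subgroup $U$ of $W$ that contains $E_m$ and none of those members, and $\At(U)=A$ by Lemma~\ref{lem:profinite}(1).
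\end{proof}

The group $U^\infty$ and the set $\At(U)$ determine each other, by Lemma~\ref{lem:profinite}(5), and will be identified from now on.

\begin{definition}
\label{defn:complex}
The graph $\XX(G)$ has as vertices the groups $U^\infty$, where $U$ is a compact, open subgroup of $G$. The vertices $U^\infty$ and $V^\infty$ are adjacent if $|\At(U)\sd\At(V)|=1$.
\end{definition}

Recall that a connected graph is \emph{median} if, for any three vertices, there is exactly one vertex lying on a geodesic between each two of them. Filling in the cubes of a median graph yields a CAT(0) cube complex, possibly of infinite dimension, see~\cite{Chepoi} and~\cite{Cornulier}. The graph and the complex will not be distinguished, and $d$ will denote the graph metric.

\begin{theorem}
\label{thm:complex}
Let $G$ be a totally disconnected, locally compact group. Then $\XX(G)$ is a CAT(0) cube complex in which
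\begin{equation}
\label{eq:distance}
d(U^\infty,V^\infty)=|\At(U)\sd\At(V)|,
\end{equation}
and its hyperplanes correspond bijectively to the local atoms. Every automorphism of $G$ induces an automorphism of $\XX(G)$, and $G$ acts by conjugation with open vertex stabilizers.
\end{theorem}
\begin{proof}
Let $A$ and $B$ be admissible and suppose that $A\not\subseteq B$. A maximal element of the finite set $A\setminus B$ is maximal in $A$, because $B$ is a lower set, and so deleting it leaves an admissible set. Repeating this step produces a path from $A$ to $A\cap B$ of length $|A\setminus B|$. There is similarly a path from $B$ to $A\cap B$ of length $|B\setminus A|$. Since each edge alters only one atom, \eqref{eq:distance} follows.

By~\eqref{eq:distance}, a vertex lies on a geodesic from $A$ to $B$ if and only if it contains $A\cap B$ and is contained in $A\cup B$. The only candidate for the median of $A$, $B$ and $C$ is therefore
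$$
(A\cap B)\cup(B\cap C)\cup(C\cap A).
$$
This is a lower set and differs finitely from $A$. Any two of its members lie together in one of $A$, $B$ and $C$, and are thus compatible. It is therefore admissible and the graph is median.

An edge that alters the atom $S$ divides the vertices, according to which of its ends is nearer, into those that contain $S$ and those that do not. Hence two edges cross the same hyperplane if and only if they alter the same atom. Every local atom is altered by some edge, because it belongs to some $\At(U)$ and is omitted by a sufficiently small open subgroup.

The construction is evidently invariant under automorphisms, and the stabilizer of $U^\infty$ contains $U$.
\end{proof}

\begin{example}
\label{ex:tree}
Let $G$ be the automorphism group of the homogeneous tree of valency $q+1$, where $q\geq5$. For an oriented edge $e$, let $R_e$ be the group that fixes every vertex outside the half-tree into which $e$ points. The product of the groups $R_{e'}$, over the $q$ edges $e'$ that continue $e$, is normal in $R_e$ with quotient $\Sym(q)$. By Lemma~\ref{lem:profinite}, $R_e$ has one atom, $S_e$, outside this product, and each other atom lies in some $R_{e'}$. The other atoms are not normalized by $S_e$, which permutes the edges $e'$ transitively, and so they are contained in $S_e$. The same reasoning gives a largest atom, $S_v$, of the vertex stabilizer $G_v$, and induction shows that
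$$
\At(G_v)=\{S_v\}\cup\{S_e\colon e\text{ points away from }v\}.
$$
These atoms are distinguished by the sets of vertices that they move. Hence, if $v$ and $w$ are at distance $n\geq1$ in the tree, then $d(G_v^\infty,G_w^\infty)=2n+2$. The tree is thus recovered from one orbit in $\XX(G)$.

The elements $x$ with $xS_ex^{-1}\preceq S_e$ are those that map the half-tree into itself. They form the maximal scale-multiplicative semigroup denoted by $G_{(w,\{e\})}$ in~\cite[Theorem~4.11]{BRW}, where $w$ is the terminal vertex of $e$.
\end{example}

\section{Translation length and multiplicative semigroups}
\label{sec:scale}

This section shows that two features of the tree case persist in general: translation is detected by the scale, and multiplicative semigroups move in a monotone fashion. Neither result is needed for Section~\ref{sec:fixed}.

The \emph{contraction group} of $x$ is $\con(x)=\{g\in G\colon x^ngx^{-n}\to1\text{ as }n\to\infty\}$. The first claim in the following is a standard property of commensurated sets, see~\cite{Cornulier}.

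\begin{prop}
\label{prop:translation}
For each $x\in G$ there is an integer $\tau(x)\geq0$ such that $d(A,x^nA)=n\tau(x)+O(1)$ as $n\to\infty$, for every vertex $A$. If $\tau(x)>0$, then $s(x)s(x^{-1})>1$ and one of $\con(x)$ and $\con(x^{-1})$ contains a local atom.
\end{prop}
\begin{proof}
Let $A=\At(U)$. Only the finitely many $\langle x\rangle$-orbits in $\Loc$ that meet $A\sd xA$ contribute to $d(A,x^nA)$, and the finite ones contribute a bounded amount. An infinite orbit may be identified with $\ZZ$, and membership of $A$ is then eventually constant in each direction. The orbit contributes $n+O(1)$ if the two constants differ and $O(1)$ if they agree. Let $\tau(x)$ be the number of orbits of the first kind. It does not depend on $A$.

If $s(x)=s(x^{-1})=1$, then $x$ normalizes a compact, open subgroup~\cite{Willis94}, so that it fixes a vertex and $\tau(x)=0$. If $\tau(x)>0$, then there are $y\in\{x,x^{-1}\}$ and $S\in\Loc$ such that the groups $y^nSy^{-n}$, $n\geq0$, are distinct atoms of $U$. Each open, normal subgroup of $U$ contains all but finitely many of them, by Lemma~\ref{lem:profinite}(2), whence $S\leqslant\con(y)$.
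\end{proof}

Following~\cite[Definition~2.1]{BRW}, a semigroup $\mathcal S\subseteq G$ is \emph{multiplicative over} the compact, open subgroup $V$ if it contains $V$ and the function $s_V(x)=[xVx^{-1}:xVx^{-1}\cap V]$ is multiplicative on $\mathcal S$. It is shown next that an atom which has been lost along such a semigroup is never regained. The proof uses the theorem of Maier and Wielandt~\cite{Wi81}: if a finite group is the product of two subgroups, then any subgroup that is subnormal in both factors is subnormal in the product.

\begin{prop}
\label{prop:interval}
Let $\mathcal S$ be multiplicative over $V$, let $x_1,x_2,\ldots\in\mathcal S$ and put $V_n=(x_1\cdots x_n)V(x_1\cdots x_n)^{-1}$. Then $\{n\geq0\colon S\in\At(V_n)\}$ is an interval for every local atom $S$.
\end{prop}
\begin{proof}
Let $i<j<k$ and put $x=x_{i+1}\cdots x_j$ and $y=x_{j+1}\cdots x_k$. Then
\begin{align*}
s_V(xy)=[V_k:V_k\cap V_i]&\leq[V_k:V_k\cap V_j]\,[V_k\cap V_j:V_k\cap V_j\cap V_i]\\
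&\leq[V_k:V_k\cap V_j]\,[V_j:V_j\cap V_i]=s_V(y)s_V(x).
\end{align*}
Equality holds throughout, which means that
$$
V_i\cap V_k\leqslant V_j\quad\text{and}\quad V_j=(V_j\cap V_k)(V_j\cap V_i).
$$
An atom $S$ common to $V_i$ and $V_k$ is therefore an atom of both factors on the right, by Lemma~\ref{lem:profinite}(1). The Maier--Wielandt theorem shows that the image of $S$ is subnormal in every finite continuous quotient of $V_j$. Hence $S\in\At(V_j)$.
\end{proof}

The sequence of vertices $V_n^\infty$ thus changes sides of each hyperplane at most twice. In particular, the sets $\At(V_n)$ converge pointwise, and their limit plays the part of the attracting end in the tree case.

\section{Groups that fix a vertex}
\label{sec:fixed}

In this section the groups with bounded orbits on $\XX(G)$ are determined, and the consequences for Kazhdan groups are drawn.

Some terminology from~\cite{BHV} will be needed. Let $Q$ be a compact subset of a topological group $H$ and let $\varepsilon>0$. Then $(Q,\varepsilon)$ is a \emph{Kazhdan pair} if $\sup_{h\in Q}\|\pi(h)v-v\|\geq\varepsilon\|v\|$ for every vector $v$ in every continuous unitary representation $\pi$ of $H$ that has no non-zero invariant vector. The group $H$ has \emph{property~(T)} if it has a Kazhdan pair. In that case every continuous action of $H$ by affine isometries of a real Hilbert space has a fixed point, by Delorme's theorem~\cite[Theorem~2.12.4]{BHV}.

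The Hilbert space to be used is the affine space, $\mathcal H$, of real functions $f$ on $\Loc$ such that $f-1_A\in\ell^2(\Loc)$ for one, and hence every, vertex $A$. By~\eqref{eq:distance},
\begin{equation}
\label{eq:norm}
\|1_A-1_B\|^2=d(A,B).
\end{equation}
The group $G$ acts on $\mathcal H$ by affine isometries, and the action is continuous because local atoms and vertices have open stabilizers.

The next lemma is a form of a theorem of Gerasimov, see~\cite{Cornulier}. It is proved directly in order to obtain a fixed vertex together with an estimate.

\begin{lemma}
\label{lem:centre}
Suppose that the subgroup $H\leqslant G$ has a bounded orbit $HA$ on $\XX(G)$. Then $H$ fixes a point $f$ in the closed convex hull of $\{1_{hA}\colon h\in H\}$, and fixes a vertex $B$ with $d(A,B)\leq4\|1_A-f\|^2$.
\end{lemma}
\begin{proof}
Let $f$ be the circumcenter of the bounded set $\{1_{hA}\colon h\in H\}$. It is fixed by $H$ and lies in the closed convex hull of that set. The conditions
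$$
f(T)\geq f(S)\ \text{ if }T\preceq S,\qquad f(S)+f(T)\leq1\ \text{ if $S$ and $T$ are incompatible}
$$
are closed and convex and are satisfied by each $1_{hA}$. Hence they are satisfied by $f$. It follows that the $H$-invariant set $B=\{S\in\Loc\colon f(S)>1/2\}$ is a lower set of pairwise compatible atoms. Since $|1_A(S)-f(S)|\geq1/2$ for every $S\in A\sd B$, there are at most $4\|1_A-f\|^2$ such $S$. Therefore $B$ is admissible, and is a vertex by Proposition~\ref{prop:admissible}.
\end{proof}

All is now in place for the main theorem.

\begin{theorem}
\label{thm:main}
Let $G$ be a totally disconnected, locally compact group.
\begin{enumerate}
\item The following are equivalent:
\begin{enumerate}
\item the orbits of $G$ on $\XX(G)$ are bounded;
\item $G$ fixes a vertex of $\XX(G)$;
\item $G$ has a compact, normal subgroup $K$ such that $G/K$ is locally prosoluble.
\end{enumerate}
\item Let $H$ be a topological group with a Kazhdan pair $(Q,\varepsilon)$ and let $\varphi\colon H\to G$ be a continuous homomorphism. Then $\varphi(H)$ normalizes the prosoluble residual of some compact, open subgroup. More precisely, for each vertex $A$ there is a vertex $B$ fixed by $\varphi(H)$ with
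\begin{equation}
\label{eq:estimate}
d(A,B)\leq\frac{4}{\varepsilon^{2}}\,\max_{h\in Q}\,d(A,\varphi(h)A).
\end{equation}
\item If $G$ has property~(T), then $G$ has a compact, normal subgroup $K$ such that $G/K$ is locally prosoluble.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Conditions (a) and (b) are equivalent by Lemma~\ref{lem:centre}. If $G$ fixes the vertex $U^\infty$, then $K=U^\infty$ is compact and normal and $U/K$ is an open prosoluble subgroup of $G/K$. Conversely, given $K$ as in~(c), choose a compact, open subgroup $U\geqslant K$ with $U/K$ prosoluble. Then $U^\infty\leqslant K$, and so $\At(U)=\At(K)$ by Lemma~\ref{lem:profinite}. This set is $G$-invariant.

(2) By Delorme's theorem, $H$ fixes a point of $\mathcal H$. Its orbits on $\XX(G)$ are therefore bounded, by~\eqref{eq:norm}. Let $f$ and $B$ be given by Lemma~\ref{lem:centre}, put $v=1_A-f$, and let $\pi$ be the representation of $H$ on the complexification of $\ell^2(\Loc)$. Then $\pi(h)v=1_{\varphi(h)A}-f$, so that $0$ lies in the closed convex hull of $\pi(H)v$. The inner product with an invariant vector is constant on this hull, and hence $v$ is orthogonal to all invariant vectors. Applying the Kazhdan inequality in their orthogonal complement gives
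$$
\varepsilon^2\|v\|^2\leq\max_{h\in Q}\|\pi(h)v-v\|^2=\max_{h\in Q}\,d(A,\varphi(h)A),
$$
where the maximum exists because the stabilizer of $A$ is open. Since $d(A,B)\leq4\|v\|^2$, \eqref{eq:estimate} follows.

(3) Apply~(2) with $H=G$, and then~(1).
\end{proof}

For simple groups the theorem gives an action of the kind anticipated in~\cite{BRW}.

\begin{corollary}
\label{cor:simple}
Suppose that $G$ is topologically simple and not locally prosoluble. Then $G$ acts continuously, faithfully and with unbounded orbits on the CAT(0) cube complex $\XX(G)$. Neither $G$ nor any lattice in $G$ has property~(T).
\end{corollary}
\begin{proof}
The group $G$ is not discrete, and so is not compact because a topologically simple profinite group is finite. Its only compact, normal subgroup is therefore trivial, and condition~(c) fails. Hence the orbits are unbounded and the kernel of the action, being a proper closed, normal subgroup, is trivial. Property~(T) passes from a lattice to the ambient group~\cite[Theorem~1.7.1]{BHV}, and so the last claim follows from Theorem~\ref{thm:main}(3).
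\end{proof}

The estimate~\eqref{eq:estimate} turns this into a bound on vertex stabilizers in graphs.

\begin{corollary}
\label{cor:graph}
Suppose that $G$ has no non-trivial compact, normal subgroup and acts vertex-transitively on a connected graph of finite valency $k$, with the stabilizer $U$ of the vertex $v$ compact and open. Put $Q=\{x\in G\colon xv\text{ is adjacent to }v\}$ and suppose that $(Q,\varepsilon)$ is a Kazhdan pair. Then each finite continuous quotient of $U$ has at most $16\,\varepsilon^{-2}\log_{60}(k!)$ non-abelian composition factors.
\end{corollary}
\begin{proof}
The only vertex of $\XX(G)$ that $G$ can fix is the trivial subgroup, which is at distance $|\At(U)|$ from $U^\infty$. By~\eqref{eq:estimate}, it suffices to show that $|\At(U)\sd\At(xUx^{-1})|\leq4\log_{60}(k!)$ for $x\in Q$. Put $W=U\cap xUx^{-1}$ and let $N$ be the kernel of the action of $U$ on the neighbors of $v$. Both $U/N$ and $W/N$ embed in $\Sym(k)$, and so each has at most $\log_{60}(k!)$ atoms. Hence $|\At(U)\sd\At(W)|\leq2\log_{60}(k!)$, by Lemma~\ref{lem:profinite}(2). The same bound holds with $xUx^{-1}$ in place of $U$.
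\end{proof}

The next consequence makes no mention of topology. A subgroup is \emph{commensurated} if it is commensurate with each of its conjugates.

\begin{corollary}
\label{cor:commensurated}
Let $\Gamma$ be a discrete group with property~(T). Then every commensurated subgroup $\Lambda$ of $\Gamma$ is commensurate with a subgroup $\Lambda'$ that induces a finite soluble permutation group on each of its orbits in $\Gamma/\Lambda'$.
\end{corollary}
\begin{proof}
Let $\varphi\colon\Gamma\to\Sym(\Gamma/\Lambda)$ be the coset action and let $G$ be the closure of its image in the topology of pointwise convergence. Then $G$ is totally disconnected and locally compact, and $\Lambda$ is the preimage of a compact, open subgroup, see~\cite[Section~3]{SW}. By Theorem~\ref{thm:main}(2), there is a compact, open subgroup $V$ such that $V^\infty$ is normalized by $\varphi(\Gamma)$, and hence by $G$. The group $\Lambda'=\varphi^{-1}(V)$ is commensurate with $\Lambda$, and $\Gamma/\Lambda'$ may be identified with $G/V$ because $\varphi(\Gamma)$ is dense. Since $V^\infty$ acts trivially on $G/V$, the group $V$ acts on each of its orbits through a finite continuous quotient of $V/V^\infty$, and that quotient is soluble.
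\end{proof}

The last consequence produces a tree from group-theoretic hypotheses alone. The condition on open subgroups holds, for example, in every group with the Howe--Moore property~\cite{CCLTV}. The proof uses the theorem of Abels~\cite{Abels}, see also~\cite{KM}: a compactly generated group $G$ whose Cayley--Abels graph has more than one end acts on a tree with no fixed vertex, one orbit of edges and compact, open edge stabilizers.

\begin{corollary}
\label{cor:tree}
Suppose that $G$ is compactly generated and that every proper open subgroup of $G$ is compact. Then $G$ is locally prosoluble modulo a compact, normal subgroup, or $G$ acts continuously, properly and cocompactly on a locally finite tree.
\end{corollary}
\begin{proof}
Fix a compact, open subgroup $U$ and a compact, symmetric generating set $Q=UQU$, and put $A=\At(U)$. The set $F=\bigcup_{x\in Q}A\sd xA$ is finite, and $A$ is $G$-invariant outside the finitely many $G$-orbits in $\Loc$ that meet $F$. If $A$ meets each of these orbits in a finite or cofinite set, then $GA$ is bounded and Theorem~\ref{thm:main}(1) gives the first alternative.

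Otherwise there is $S\in\Loc$ that has infinitely many conjugates in $A$ and infinitely many outside $A$. Its normalizer is then a proper open subgroup, and so is compact. Consider the Cayley--Abels graph, in which $gU$ is adjacent to $gxU$ for $x\in Q$, and color $gU$ according to whether $S\in gA$. Both colors occur infinitely often because $U$ has finite orbits on $\Loc$. If $gU$ and $gxU$ have different colors, then $g^{-1}Sg\in F$, which confines $g$ to finitely many cosets of the normalizer of $S$. Hence only finitely many edges join the two colors, and the graph has more than one end.

In the tree given by the theorem of Abels the vertex stabilizers are proper open subgroups, and hence compact. Edge stabilizers have finite index in them. The tree is therefore locally finite and the action is proper and cocompact.
\end{proof}

\begin{remark}
\label{rem:sharp}
~\\[-3ex]
\begin{enumerate}
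\item The subgroup $K$ in Theorem~\ref{thm:main}(3) cannot be omitted. If $\Gamma$ is an infinite discrete Kazhdan group, then $\Alt(5)^\Gamma\rtimes\Gamma$ has property~(T) and is not locally prosoluble.
\item Apart from the estimates, the proofs use only the boundedness of orbits on cube complexes, which is the weaker property FW of~\cite{Cornulier}. For discrete $H$, that property is also necessary for the conclusion of Theorem~\ref{thm:main}(2) to hold for all $G$ and $\varphi$. To see this, let $H$ act on a set $X$ and let $M\subseteq X$ be such that each $M\sd hM$ is finite. Let $L$ be the group of functions $X\to\Alt(5)$ that are trivial at all but finitely many points outside $M$, and give $G=L\rtimes H$ the topology in which $U=\Alt(5)^M$ is compact and open. The atoms of $U$ are its coordinate factors, and so $d(\At(U),h\At(U))=|M\sd hM|$.
\item The automorphism group of any locally finite Cayley graph of a Kazhdan group contains that group as a lattice. Theorem~\ref{thm:main}(3) therefore applies to it.
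\end{enumerate}
\end{remark}

\section{Conclusion}
\label{sec:conclusion}

This last section compares $\XX(G)$ with the structure space proposed in~\cite{BRW} and indicates what remains to be done.

The complex has several of the features sought there. It is defined for every $G$, it is invariant under automorphisms, and the action on it is faithful for the simple groups of Corollary~\ref{cor:simple}. In Example~\ref{ex:tree} it yields the tree and some of the maximal scale-multiplicative semigroups. It need not be locally finite or finite-dimensional, however, as the groups in Remark~\ref{rem:sharp}(2) show when $M$ is infinite.

The information that it carries is also different. It is observed in~\cite{BRW} that maximal scale-multiplicative semigroups do not distinguish $\operatorname{PSL}(2,\mathbb Q_p)$ from the group of type-preserving automorphisms of its tree. When $p\geq5$ the complex does distinguish them, since the first group is locally pro-$p$ and fixes a vertex, while the second has unbounded orbits. The same example displays the limitation noted in the introduction, for the tree of $\operatorname{PSL}(2,\mathbb Q_p)$ is seen by the semigroups and not by the atoms.

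The limitation arises because abelian composition factors cannot be named individually: passing from $(\ZZ/p\ZZ)^{\mathbb N}$ to an open subgroup of index $p$ discards infinitely many subgroups of order $p$. No other choice of subgroups can overcome this in general, because $\operatorname{SL}(3,\mathbb Q_p)$ has property~(T) and so has bounded orbits in every continuous action on a CAT(0) cube complex. A geometry for locally pro-$p$ groups must therefore be of another kind, and the scale remains the natural source for it.

Between the locally pro-$p$ groups and the groups treated here lie the locally prosoluble groups in which more than one prime is involved. The methods of this paper do not reach them.

\begin{question}
\label{qu:prop}
Is every topologically simple, totally disconnected, locally compact group with property~(T) locally pro-$p$ for some prime $p$?
\end{question}

\end{document}
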